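\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\sE}{\mathsf E}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sU}{\mathsf U}
\newcommand{\sM}{\mathsf M}
\newcommand{\hs}{\mathrm{hs}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\eqd}{\overset{d}{=}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Half-space KPZ from two non-intersecting paths]{The half-space KPZ equation from two non-intersecting paths in full space}
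\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the stochastic heat equation on a half-line, started from a point mass at the boundary. We show that at a fixed time, as a process in space, it has the law of the area $\int (f\,dg-g\,df)$ spanned by two solutions $f,g$ of the equation on the whole line which are driven by the same noise. This holds for every Robin boundary condition and for the Dirichlet condition. At zero temperature we obtain a variational formula for the half-space Airy process, at every boundary parameter, in terms of two disjoint paths in the full-space directed landscape. Both results are limits of an exact identity between pairs of non-intersecting O'Connell--Yor polymers and the half-space log-gamma polymer. We prove this identity by computing the invariant measure of a linear diffusion on skew-symmetric matrices.
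\end{abstract}

\maketitle

\section{Introduction}

Let $\cA_1>\cA_2>\cdots$ be the stationary Airy line ensemble \cite{PS,CH1}, whose top curve is the Airy$_2$ process. Johansson \cite{Joh} proved that
\begin{equation}\label{goe}
\PP\Big(\max_{x\in\R}\big\{2\cA_1(x)-2x^2\big\}\le s\Big)=F_{\rm GOE}(2^{-1/3}s).
\end{equation}
A direct proof was given in \cite{CQR}, starting from a Fredholm determinant for the probability that $\cA_1$ stays below a barrier. Borodin, Corwin and Remenik \cite{BCR} showed that such ``path-integral'' determinants compute the expectations of multiplicative functionals in general ensembles of non-intersecting paths.

The right-hand side of \eqref{goe} is also the boundary distribution of KPZ growth in a half-space, at the critical value of the boundary parameter \cite{BR,BBCS}. Half-space growth has a whole family of limit processes, one for each value of that parameter, and they are Pfaffian rather than determinantal. One may therefore ask whether all of them are continuum statistics of the full-space model at a fixed time. At the critical parameter this is known. One takes two paths in the same environment, allows them to overlap, and lets them end at a common free point. This goes back to \cite{BR}, was lifted to the log-gamma polymer in \cite{BOZ}, and has recently been developed for the directed landscape by Syed \cite{Syed}. That construction has no parameter to vary.

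In this article we answer the question for every boundary parameter, both at zero temperature and for the KPZ equation. The two paths must now be forbidden to intersect. The simplest instance of our results is
\begin{equation}\label{gse}
\PP\Big(\max_{x\in\R}\big\{\cA_1(x)+\cA_2(x)-2x^2\big\}\le s\Big)=F_{\rm GSE}(2^{-1/3}s),
\end{equation}
with $F_{\rm GSE}$ normalized as in \cite{BBCS}. The event in \eqref{gse} is not multiplicative over the curves, so it lies outside the scope of \cite{BCR}.

Throughout, $\eqd$ between processes means equality of finite dimensional distributions.

\subsection{The half-space KPZ equation as an area}

Let $\xi$ be space-time white noise, and let $Z_y(t,x)$ solve the stochastic heat equation
\begin{equation}\label{she}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi
\end{equation}
on $\R$ with initial data $\delta_y$. We use the same noise for all $y$, and a version which is jointly continuous and positive for $t>0$ \cite{AJRS}. Let $B$ be an independent standard Brownian motion and set
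\[
Y^A(t,x)=\int_0^\infty e^{B(y)-(A+\frac12)y}Z_y(t,x)\,dy\quad(A\in\R),\qquad Y^\infty=Z_0 .
\]
These also solve \eqref{she} on $\R$. For continuous $f>0$ and $g$ such that $g/f$ is non-decreasing, define
\[
\omega(f,g)=\int_\R f^2\,d(g/f).
\]
For smooth functions this equals $\int(f\,dg-g\,df)$, which is twice the area swept out by the vector $(f(x),g(x))$.

Now consider \eqref{she} on $x>0$ with the boundary condition $\partial_xZ=AZ$ at $x=0$. We write $A=\infty$ for the Dirichlet condition. With $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$, the heat kernels are
\begin{align*}
P^A_t(x,y)&=p_t(x-y)+p_t(x+y)-2A\int_0^\infty e^{-Az}p_t(x+y+z)\,dz,\\
P^\infty_t(x,y)&=p_t(x-y)-p_t(x+y)\qquad(x>0).
\end{align*}
By convention $P^\infty_t(0,y)=\frac{2y}tp_t(y)$ is the normal derivative at $x=0$. The solution started from the boundary point is
\begin{equation}\label{chaos}
Z^A(t,u)=\sum_{k\ge0}\int_{0<\tau_1<\dots<\tau_k<t}\int_{\R_+^k}\prod_{j=0}^kP^A_{\tau_{j+1}-\tau_j}(x_j,x_{j+1})\prod_{j=1}^k\xi(d\tau_j\,dx_j),
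\end{equation}
where $(\tau_0,x_0)=(0,0)$ and $(\tau_{k+1},x_{k+1})=(t,u)$. Its logarithm is the narrow wedge solution of the half-space KPZ equation.

\begin{theorem}\label{thm:kpz}
Fix $t>0$ and $A\in\R\cup\{\infty\}$. For each $u\ge0$ the function $Y^A(t,\cdot)/Z_{-u}(t,\cdot)$ is almost surely non-decreasing, and
\[
\big(Z^A(2t,u)\big)_{u\ge0}\ \eqd\ \Big(\omega\big(Z_{-u}(t,\cdot),\,Y^A(t,\cdot)\big)\Big)_{u\ge0}.
\]
\end{theorem}

The right-hand side involves no boundary. It is the partition function of two non-intersecting continuum polymers which meet at a free point at time $t$. The theorem concerns one time and one value of $A$, and we make no claim about joint laws in these variables.

\subsection{The half-space Airy processes}

Let $\cL$ be the directed landscape \cite{DOV}. Following \cite{DZ1}, let $\cL((y_1,y_2),0;(x_1,x_2),1)$ be the largest total length of two paths from $(y_i,0)$ to $(x_i,1)$ which are disjoint at times in $(0,1)$. Let $\cL^\rho$, $\rho\in\R\cup\{-\infty\}$, be the half-space directed landscape \cite{DZ2}. Up to scaling and a parabola, $u\mapsto\cL^\rho(0,0;u,2)$ is the half-space Airy process \cite{SI,BBCS}. The value $\rho=0$ is critical, and $\rho=-\infty$ describes the whole subcritical phase.

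\begin{theorem}\label{thm:dl}
We have
\[
\big(\cL^{-\infty}(0,0;u,2)\big)_{u\ge0}\ \eqd\ \Big(\sup_{x\in\R}\cL\big((-u,0),0;(x,x),1\big)\Big)_{u\ge0},
\]
and, for $\rho\in\R$ and a standard Brownian motion $B$ independent of $\cL$,
\[
\big(\cL^{\rho}(0,0;u,2)\big)_{u\ge0}\ \eqd\ \Big(\sup_{x\in\R,\,y\ge0}\big\{\sqrt2B(y)+2\rho y+\cL\big((-u,y),0;(x,x),1\big)\big\}\Big)_{u\ge0}.
\]
\end{theorem}

Formula \eqref{gse} is the case $u=0$ of the first identity.

\subsection{Non-intersecting paths and the half-space log-gamma polymer}

Fix $N\ge3$, write $n=N-1$, and let $a_1,\dots,a_N$ be real numbers with $a_i+a_j>0$ for $i\ne j$. Let $W_i(s)=B_i(s)-a_is$, where the $B_i$ are independent standard Brownian motions. The O'Connell--Yor partition function \cite{OY} of paths descending from line $m$ at time $0$ to line $j\le m$ at time $s$ is
\[
b_s(m,j)=\int_{0=s_{m+1}<s_m<\dots<s_{j+1}<s_j=s}\exp\Big(\sum_{i=j}^m\big(W_i(s_i)-W_i(s_{i+1})\big)\Big)\,ds_m\cdots ds_{j+1}.
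\]
We put $b_s(m,j)=0$ for $j>m$. For $m<m'$, the partition function of two non-intersecting paths which start on lines $m,m'$ and stop together on lines $1,2$ at a free time is
\begin{equation}\label{Omega}
\Omega_{m,m'}=\int_0^\infty\big[b_s(m,1)b_s(m',2)-b_s(m,2)b_s(m',1)\big]\,ds .
\end{equation}

On the other side, let $w_{ij}$, $1\le i\le j\le n$, be independent. Here $1/w_{ij}$ has the Gamma$(a_i+a_j)$ law for $i<j$, and $1/w_{ii}$ has the Gamma$(a_i+a_N)$ law. The half-space log-gamma partition function $Z^\hs(m,n)$ is the sum of $\prod_{(i,j)\in\pi}w_{ij}$ over up-right paths $\pi$ from $(1,1)$ to $(m,n)$ inside $\{i\le j\}$.

\begin{theorem}\label{thm:finite}
$\big(\Omega_{m,N}\big)_{1\le m\le n}\eqd\big(Z^\hs(m,n)\big)_{1\le m\le n}$.
\end{theorem}

In fact we find the law of the whole skew-symmetric matrix $\Omega$. Its solid minors form the half-space Whittaker process (Theorem \ref{thm:minors}).

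\subsubsection{Related identities}
Barraquand and Wang \cite{BW} matched half-space point-to-line partition functions with full-space point-to-point ones. Parekh \cite{Par} related the boundary value $Z^A(t,0)$ to a Dirichlet solution. These are identities between single random variables, whereas the theorems above describe the point-to-point half-space process.

For one path with a free endpoint, the Brownian model was solved by Nguyen and Remenik \cite{NR} and by FitzGerald and Warren \cite{FW}. We borrow from \cite{FW} the idea of treating a point-to-line quantity as an invariant measure. The matrix $\Omega$ is a block of the exponential functional of Brownian motion for the root system $D_N$. Such functionals were studied in \cite{BO}, and Chhaibi \cite{Chh} found their law in Lusztig's coordinates. What is new here is the law in Gelfand--Tsetlin coordinates, which reveals the half-space polymer. At zero temperature and for $m=n$ there is a combinatorial precursor: Jang and Kwon \cite{JK} express the shape in Burge's correspondence of type $D$ through ``double paths''.

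\subsection{Outline}
Section \ref{sec:paths} states the result on minors and deduces Theorem \ref{thm:finite}. Section \ref{sec:inv} proves that result. Section \ref{sec:limits} derives Theorems \ref{thm:kpz} and \ref{thm:dl} from three convergence statements, which are proved in Appendix \ref{app}.

\section{Two non-intersecting paths in a Brownian environment}\label{sec:paths}

\subsection{A diffusion on skew-symmetric matrices}

Let $e_1,\dots,e_N$ be the standard basis of $\R^N$. Put $Ee_j=e_{j+1}$, with $e_{N+1}=0$, and $J=e_1e_2^T-e_2e_1^T$. In matrix form,
\[
db_s=b_s\big(E\,ds+{\circ}\,d\mathbf W\big),\qquad b_0=I,\qquad \Omega=\int_0^\infty b_sJb_s^T\,ds,
\]
where $\mathbf W={\rm diag}(W_1,\dots,W_N)$ and $\circ$ denotes the Stratonovich differential.

Fix rows $m<m'$, and let $y_{jk}(s)$ be the minor of $b_s$ in these rows and in columns $j<k$. With $y_{kk}=y_{j,N+1}=0$ we have
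\begin{equation}\label{minorSDE}
dy_{jk}=(y_{j+1,k}+y_{j,k+1})\,ds+y_{jk}\circ d(W_j+W_k).
\end{equation}
Iterating, $y_{jk}(s)$ is the integral of $e^{\rm weight}$ over the jump times of two non-intersecting paths from lines $m,m'$ to lines $j,k$. Here the weight is the sum of the increments of the $W_i$ along both paths. The paths always occupy two different lines, and $B_i(s)=o(s)$. Hence almost surely
\begin{equation}\label{decay}
{\rm weight}\le C-cs
\end{equation}
for some $c>0$ and a random $C$. So the $y_{jk}$ are non-negative and decay exponentially, and \eqref{Omega} converges.

On the space of real skew-symmetric $N\times N$ matrices consider the vector fields
\[
V:\ X\mapsto EX+XE^T+J,\qquad D_i:\ X\mapsto e_ie_i^TX+Xe_ie_i^T .
\]
Let $X_s$ solve the linear equation $dX=V(X)\,ds+\sum_iD_i(X)\circ dW_i$. Its generator is
\[
\cG=V+\sum_{i=1}^N\big(\tfrac12D_i^2-a_iD_i\big).
\]

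\begin{lemma}\label{lem:unique}
Any invariant probability measure of $X_s$ is the law of $\Omega$.
\end{lemma}

\begin{proof}
Let $g_{S,s}$ solve $d_Sg=(E\,dS+{\circ}\,d\mathbf W)g$ with $g_{s,s}=I$. Then
\[
X_S=g_{S,0}X_0g_{S,0}^T+\int_0^Sg_{S,s}Jg_{S,s}^T\,ds .
\]
The matrix $g_{S,S-s}$ is $b_s$ built from the reversed paths $W_i(S)-W_i(S-\cdot)$. Therefore $X_S$ has the law of $b_SX_0b_S^T+\int_0^Sb_sJb_s^T\,ds$. Since $X_0$ is skew-symmetric, the entries of the first term are linear combinations of $2\times2$ minors of $b_S$, and they tend to zero. Thus $X_S\to\Omega$ in law for every $X_0$.
\end{proof}

\subsection{The law of the minors}

Write $X[I|I']$ for the minor of $X$ with rows $I$ and columns $I'$, both in increasing order. Write $i..j$ for an interval of integers. For $1\le k\le m\le n$ set
\[
T^m_k=X[m-k+1..m\,|\,N-k+1..N],\qquad T^m_0=1,\qquad z^m_k=T^m_k/T^m_{k-1}.
\]
Let $\cO$ be the open set of skew-symmetric matrices on which all $T^m_k$ are positive.

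\begin{lemma}\label{lem:coord}
The map $X\mapsto(z^m_k)$ is a diffeomorphism from $\cO$ onto $(0,\infty)^{N(N-1)/2}$, and
\[
\mu:=\prod_{k\le m}\frac{dz^m_k}{z^m_k}=\frac{\prod_{i<j}dX_{ij}}{\prod_{m=1}^nT^m_m}.
\]
\end{lemma}

\begin{proof}
The top left position of $T^m_k$ is $(i,j)=(m-k+1,N-k+1)$. This gives a bijection between the pairs $(k,m)$ and the pairs $i<j$. We have $T^m_k=X_{ij}T^m_{k-1}+R$, where $T^m_{k-1}$ and $R$ involve only entries whose indices have sum larger than $i+j$. So $X\mapsto(T^m_k)$ is triangular and invertible, with Jacobian $\prod T^m_{k-1}$. Finally $\prod dz/z=\prod dT/T$ and $\prod_{k\le m}T^m_{k-1}/T^m_k=1/T^m_m$.
\end{proof}

On $\cO$ define
\begin{gather*}
\chi_m=\frac{T^m_m}{T^{m-1}_{m-1}}\quad(1\le m\le n),\qquad \chi_N=\prod_{k=1}^n(z^n_k)^{(-1)^{k-1}},\\
F=\frac1{z^n_n}+\sum_{1\le k\le m\le n-1}\Big(\frac{z^m_k}{z^{m+1}_k}+\frac{z^{m+1}_{k+1}}{z^m_k}\Big),\qquad
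\Phi=e^{-F}\prod_{m=1}^N\chi_m^{-a_m}.
\end{gather*}
The next statement is due to O'Connell, Sepp\"al\"ainen and Zygouras \cite{OSZ}. We recall its derivation in order to fix the normalization.

\begin{proposition}\label{prop:osz}
The measure $\Phi\mu$ is finite. Under the normalized measure $\nu$, the vector $(z^m_1)_{m\le n}$ has the law of $(Z^\hs(m,n))_{m\le n}$, and $F$ is integrable.
\end{proposition}

\begin{proof}
By \cite[Sections 3 and 5]{OSZ}, the geometric RSK correspondence $\tilde w\mapsto t$ is a bijection of the set of symmetric $n\times n$ matrices with positive entries. It preserves the measure $\prod_{i\le j}d\tilde w_{ij}/\tilde w_{ij}$. The entry $t_{mn}$ is the partition function of all up-right paths from $(1,1)$ to $(m,n)$. Moreover, with $t_{0j}=t_{i0}=0$,
\begin{gather*}
\sum_{i,j}\frac1{\tilde w_{ij}}=\frac1{t_{11}}+\sum_{i,j}\frac{t_{i-1,j}+t_{i,j-1}}{t_{ij}},\qquad
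\prod_{k=1}^mt_{m-k+1,n-k+1}=\prod_{i\le m}\prod_j\tilde w_{ij},\\
\prod_{k=1}^n(t_{n-k+1,n-k+1})^{(-1)^{k-1}}=4^{\lfloor n/2\rfloor}\prod_i\tilde w_{ii}.
\end{gather*}
Take $\tilde w_{ij}=w_{ij}$ for $i<j$ and $\tilde w_{ii}=w_{ii}/2$, and set $z^m_k=2t_{m-k+1,n-k+1}$. The first identity gives $F=\sum_{i\le j}1/w_{ij}$, which is integrable. The other two show that, up to constants, $\chi_m=\prod_j\tilde w_{mj}$ for $m\le n$ and $\chi_N=\prod_iw_{ii}$. Hence $z$ has law proportional to $\Phi\mu$. A path in $\{i\le j\}$ with $l$ diagonal sites has $2^{l-1}$ unfoldings, each carrying $2^{-l}$ times its weight. So $z^m_1=Z^\hs(m,n)$.
\end{proof}

\begin{theorem}\label{thm:minors}
The matrix $\Omega$ has law $\nu$. In particular it lies in $\cO$ almost surely.
\end{theorem}

Since $z^m_1=X_{m,N}$, Theorem \ref{thm:finite} follows from Theorem \ref{thm:minors} and Proposition \ref{prop:osz}.

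\section{The invariant measure}\label{sec:inv}

By Lemma \ref{lem:unique} we have to show that $\nu$ is invariant for $X_s$. For $1\le k\le m\le n$ let
\[
C_k(m)=\frac{X[m-k+1..m\,|\,N-k,\,N-k+2..N]}{T^m_k}.
\]
Attach functions $\varphi_j$ to the simple roots $\alpha_j$ of $D_N$ by
\[
\alpha_0=e_1+e_2,\quad \varphi_0=1/z^n_n;\qquad
\alpha_j=e_{j+1}-e_j,\quad\varphi_j=C_{N-j}(N-j)\quad(1\le j\le n),
\]
and put $h=\sum_{j=0}^n\varphi_j\alpha_j\in\R^N$. Let $\sigma_m=e_{N+1-m}$ for $m\le n$ and $\sigma_N=(-1)^Ne_1$. These vectors form an orthonormal basis. We write $D=(D_1,\dots,D_N)$.

\begin{lemma}\label{lem:F}
On $\cO$ the functions $\varphi_j$ are positive and $F=\sum_{j=0}^n\varphi_j$.
\end{lemma}

\begin{lemma}\label{lem:der}
On $\cO$ we have $D\varphi_j=-\varphi_j\alpha_j$ and, for $1\le m\le N$,
\[
D\log\chi_m=e_m+\sigma_m,\qquad V\log\chi_m=\sigma_m\cdot h .
\]
Moreover $\sum_{m=1}^nV\log T^m_m=\sum_{j=0}^n\varphi_j$.
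\end{lemma}

\begin{lemma}\label{lem:lax}
On $\cO$ we have $V\sum_{j=0}^n\varphi_j=-\frac12|h|^2$.
\end{lemma}

The lemmas are proved at the end of the section.

\begin{proof}[Proof of Theorem \ref{thm:minors}]
We first compute the formal adjoint $\cG^*\Phi$ with respect to $\mu$. The $D_i$ are constant vector fields in the coordinates $\log z^m_k$, so they preserve $\mu$. The linear part of $V$ is nilpotent, so $V$ preserves Lebesgue measure. By Lemmas \ref{lem:coord}, \ref{lem:F} and \ref{lem:der}, this gives ${\rm div}_\mu V=-F$.

Let $a'=\sum_ma_m\sigma_m$, so that $|a'|=|a|$. The three lemmas above, together with $|\alpha_j|^2=2$, give
\[
D\log\Phi=h-a'-a,\qquad \sum_iD_i^2\log\Phi=-2F,\qquad V\log\Phi=\tfrac12|h|^2-a'\cdot h .
\]
Therefore
\begin{align*}
\frac{\cG^*\Phi}{\Phi}&=-V\log\Phi-{\rm div}_\mu V+\tfrac12\sum_iD_i^2\log\Phi+\tfrac12|D\log\Phi|^2+a\cdot D\log\Phi\\
&=a'\cdot h-\tfrac12|h|^2+F-F+\tfrac12|h-a'|^2-\tfrac12|a|^2=0 .
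\end{align*}
So $\int\cG\psi\,d\nu=0$ for $\psi\in C_c^\infty(\cO)$.

Next we show that the boundary of $\cO$ contributes nothing. Let $\psi$ be smooth and compactly supported in the space of all skew-symmetric matrices. Let $\kappa$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set $\kappa_R=\kappa(F/R)$.

On $\{F\le2R\}$ we have $z^n_n\ge1/2R$. The ratios in $F$ then bound each $z^m_m$ from below, and in turn each $z^m_k$. So all $T^m_k$ are bounded away from zero on this set, and $\psi\kappa_R\in C^\infty_c(\cO)$. By the lemmas, $|DF|\le CF$ and $|\cG F|\le C(F+F^2)$. Hence
\[
|\cG(\psi\kappa_R)-\kappa_R\cG\psi|\le C(1+F)\mathbf 1_{F\ge R}.
\]
Since $F$ is integrable, letting $R\to\infty$ gives $\int\cG\psi\,d\nu=0$.

By Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK}, this identity for all such $\psi$ implies that the martingale problem for $\cG$ has a stationary solution with marginal $\nu$. The coefficients of the equation for $X_s$ are Lipschitz, so the martingale problem is well posed. Thus $\nu$ is invariant.
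\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:F}]
For $1\le k<m\le n$ let
\[
R_k(m)=\frac{X[m-k,\,m-k+2..m\,|\,N-k+1..N]}{T^m_k},
\]
and let $R_0=0$. We claim that
\begin{align}
C_k(m)-C_k(m+1)&=z^{m+1}_{k+1}/z^m_k&&(1\le k\le m\le n-1),\label{id1}\\
R_k(m+1)-R_{k-1}(m)&=z^m_k/z^{m+1}_k&&(1\le k\le m\le n-1),\label{id2}\\
C_k(n)&=R_{k-1}(n)&&(1\le k\le n).\label{id3}
\end{align}

The first two identities do not use skew-symmetry. For \eqref{id1}, take the block with rows $m-k+1..m+1$ and columns $N-k..N$. Jacobi's identity for its first and last rows and its first two columns reads
\[
T^{m+1}_{k+1}T^m_{k-1}=T^m_kT^{m+1}_k\big(C_k(m)-C_k(m+1)\big).
\]
For $k=1$, \eqref{id2} is the definition. For $k\ge2$, take the same rows, labelled $0,\dots,k$, and the columns $N-k+1..N$. Let $M_i$ be the minor without row $i$, and $M_{ij}$ the minor without rows $i,j$ and without the first column. The Pl\"ucker relation $M_1M_{0k}-M_0M_{1k}=M_kM_{01}$, divided by $M_0M_{0k}$, is \eqref{id2}.

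For $k=1$, \eqref{id3} says that $X_{nn}=0$. For $k\ge2$ let $S$ be the principal submatrix of $X$ with indices $N-k..N$, relabelled $0,\dots,k$. Since $T^n_k\ne0$, there is a vector $x$ with $x_0=1$ and $(Sx)_i=0$ for $i<k$. Since $T^n_{k-1}\neq0$, there is a vector $y$ with $y_0=1$, $y_k=0$ and $y^TS=(p,q,0,\dots,0)$ for some $p,q$. By Cramer's rule $x_1=-C_k(n)$ and $y_1=-R_{k-1}(n)$. Also $q\ne0$, because $T^n_k\ne0$. Now $y^TSx=0$ by the supports of $y$ and $Sx$, and $y^TSy=0$ by skew-symmetry. So $p+qx_1=p+qy_1=0$, which proves \eqref{id3}.

Telescoping the three identities, we obtain
\[
\varphi_{N-k}=C_k(k)=\sum_{m=k}^{n-1}\frac{z^{m+1}_{k+1}}{z^m_k}+\sum_{i=1}^{k-1}\frac{z^{n-k+i}_i}{z^{n-k+i+1}_i}\qquad(1\le k\le n).
\]
As $k$ varies, each term of $F-1/z^n_n$ appears exactly once.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:der}]
The field $D_i$ multiplies a minor by the number of times that $i$ occurs among its row and column indices. This gives $D\varphi_j$, and $D\log\chi_m$ for $m\le n$.

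The linear part of $V$ acts on a minor as a derivation which lowers one row or column index by one. In $T^m_m$ the only non-zero term comes from the first column. The constant part $J$ contributes only when $m=n$, through the top left entry $X_{12}$, whose cofactor is $T^n_{n-1}$. Hence
\[
V\log T^m_m=\varphi_{N-m}+\mathbf 1_{m=n}\,\varphi_0 .
\]
This gives the last claim. The coordinates of $h$ are
\[
h_1=\varphi_0-\varphi_1,\qquad h_2=\varphi_0+\varphi_1-\varphi_2,\qquad h_i=\varphi_{i-1}-\varphi_i\quad(i\ge3),
\]
with $\varphi_N=0$. So we also get $V\log\chi_m=h_{N+1-m}$ for $m\le n$.

It remains to treat $\chi_N$. Let $\pf_k$ be the Pfaffian of $X$ on the interval $N-k..N$ if $k$ is odd, and on $N-k..N-1$ if $k$ is even, with $\pf_0=1$. Cayley's formula for almost principal minors of a skew-symmetric matrix (see \cite{Knu}) gives $T^n_k=\pf_k\,\pf_{k-1}$. Consequently
\[
\chi_N=(\pf_n/\pf_{n-1})^{(-1)^N}.
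\]
Counting indices gives $D\log\chi_N=e_N+(-1)^Ne_1$. The interval of $\pf_n$ starts at $1$, so the linear part of $V$ annihilates $\pf_n$. The interval of $\pf_{n-1}$ starts at $2$, so the constant part annihilates $\pf_{n-1}$. Splitting $V\log T^n_n$ into these two parts, we find $V\pf_n=\varphi_0\,\pf_n$ and $V\pf_{n-1}=\varphi_1\,\pf_{n-1}$. Thus $V\log\chi_N=(-1)^Nh_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lax}]
The identity says that a certain Lax matrix is nilpotent, a device familiar from the Toda lattice \cite{Kos}.

Give $\R^{2N}$ the ordered basis $e_N,\dots,e_1,\bar e_1,\dots,\bar e_N$. Let $\sQ$ be the antidiagonal matrix of ones, which is the Gram matrix of the symmetric form pairing $e_j$ with $\bar e_j$. Assign degree $j-1$ to $e_j$ and degree $1-j$ to $\bar e_j$. This grades matrices, and it defines a block structure with blocks of sizes $1,\dots,1,2,1,\dots,1$. The Chevalley generators of $\mathfrak{so}(\sQ)$ are
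\[
\sE_0:\ \bar e_2\mapsto e_1,\ \ \bar e_1\mapsto-e_2,\qquad
\sE_j:\ e_j\mapsto e_{j+1},\ \ \bar e_{j+1}\mapsto-\bar e_j\quad(1\le j\le n),
\]
with the other basis vectors sent to zero. They have degree $1$, and the $\sE_j^T$ span the degree $-1$ part of $\mathfrak{so}(\sQ)$. We have $\tr\sE_i\sE_j^T=2\delta_{ij}$ and $[\sE_i,\sE_j^T]=0$ for $i\ne j$. The matrix $[\sE_j,\sE_j^T]$ is diagonal, with entries $(\alpha_j)_i$ at $e_i$ and $-(\alpha_j)_i$ at $\bar e_i$. Put $\sE=\sum_j\sE_j$.

Let $v_j=\bar e_j+Xe_j$, and let $\sM$ be the matrix with columns $v_1,\dots,v_N,e_N,\dots,e_1$. Skew-symmetry of $X$ gives $\sM^T\sQ\sM=\sQ$. Denote the derivative along $V$ by a prime. Then $v_j'=\sE v_j+v_{j-1}$, with $v_0=0$, and $e_j'=0=\sE e_j-e_{j+1}$. Hence
\[
\sM'=\sE\sM+\sM\sU
\]
for a strictly upper triangular matrix $\sU$.

For $m\le n$ the leading principal minor of $\sM$ of order $m$ is $\pm T^m_m$. Since $\sM^{-1}=\sQ\sM^T\sQ$, the same is true of the minor of order $2N-m$. So on $\cO$ there is a unique factorization $\sM=\sL\sP$, where $\sL$ is block lower triangular with identity diagonal blocks and $\sP$ is block upper triangular. The involution $\sM\mapsto\sQ(\sM^T)^{-1}\sQ$ fixes $\sM$ and preserves both groups, so it fixes $\sL$. Therefore the degree $-1$ component $\sL_{-1}$ of $\sL$ lies in $\mathfrak{so}(\sQ)$. We claim that
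\[
\sL_{-1}=\sum_{j=0}^n\varphi_j\sE_j^T .
\]
Indeed, for $k\le n$ the entry of $\sL$ in position $(q,k)$ is $\sM[1..k-1,q\,|\,1..k]/\sM[1..k\,|\,1..k]$. Transposing both minors, the entry in row $e_j$ and column $e_{j+1}$ becomes $C_{N-j}(N-j)=\varphi_j$. For the entry in row $\bar e_1$ and column $e_2$, note that the last row of the numerator is $(1,0,\dots,0)$. Reversing the $k$ rows of a minor and transposing it produces the sign $(-1)^{k(k+1)/2}$. So this entry is
\[
(-1)^{n+1}\frac{(-1)^{n(n-1)/2}\,T^n_{n-1}}{(-1)^{n(n+1)/2}\,T^n_n}=-\varphi_0,
\]
as claimed.

The equation for $\sM'$ now gives
\[
\sL^{-1}\sE\sL=\sL^{-1}\sL'+\sP'\sP^{-1}-\sP\sU\sP^{-1}.
\]
The last two terms have no components of negative degree. So the components of $\sL^{-1}\sE\sL$ in degrees $1$, $0$, $-1$ are $\sE$, $[\sE,\sL_{-1}]$, $\sL_{-1}'$, and there are none of higher degree. Taking the trace of its square,
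\[
0=\tr\sE^2=2\tr(\sE\sL_{-1}')+\tr\big([\sE,\sL_{-1}]^2\big)=4\sum_j\varphi_j'+2|h|^2.\qedhere
\]
\end{proof}

\section{Scaling limits}\label{sec:limits}

The three propositions in this section are proved in the appendix. All convergence in law is joint over finitely many values of $u$.

\subsection{The KPZ equation}

Fix $t$ and $A$, and take
\[
\lambda=\sqrt{N/t},\qquad a_1=\dots=a_n=\lambda+\tfrac12,\qquad m=n-\lfloor u\lambda\rfloor .
\]
If $A\in\R$, put $a_N=A+\frac12$ and $\iota=0$. If $A=\infty$, put $a_N=\lambda+\frac12$ and $\iota=1$. In the second case we may assume $u>0$, since both sides in Theorem \ref{thm:kpz} vanish at $u=0$.

\begin{proposition}\label{prop:half}
As $N\to\infty$, $\lambda^{m+n+\iota}Z^\hs(m,n)$ converges in law to $Z^A(2t,u)$, and its mean converges to $P^A_{2t}(0,u)$.
\end{proposition}

\begin{proposition}\label{prop:full}
The ratio $Y^A(t,\cdot)/Z_{-u}(t,\cdot)$ is almost surely non-decreasing, and $\lambda^{m+n+\iota}\Omega_{m,N}$ converges in law to $\omega(Z_{-u}(t,\cdot),Y^A(t,\cdot))$.
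\end{proposition}

Theorem \ref{thm:kpz} follows from these two propositions and Theorem \ref{thm:finite}. Limits of the first kind go back to \cite{AKQ} and, in a half-space, to \cite{Wu,Par}. We include a proof which covers all $A$ in the form we need.

\subsection{The directed landscape}

Let $G_m(a)$ be the largest weight of two non-intersecting paths which start on lines $m,N$ at time $0$ and stop together on lines $1,2$ at any time. Let $H(m,n)$ be the last passage time from $(1,1)$ to $(m,n)$ in $\{i\le j\}$, with independent exponential weights of rate $a_i+a_j$ for $i<j$ and rate $a_i+a_N$ for $i=j$.

\begin{corollary}\label{cor:zero}
$(G_m(a))_{m\le n}\eqd(H(m,n))_{m\le n}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:finite} with parameters $\varepsilon a$. As $\varepsilon\to0$, the variables $\varepsilon\log w_{ij}$ converge in law to the exponential weights. So $\varepsilon\log Z^\hs$ converges to $H$. By Brownian scaling, $\Omega_{m,N}$ is a power of $\varepsilon$ times the integral of $e^{{\rm weight}/\varepsilon}$ over the cone of jump and stopping times, where the weight now uses the parameters $a$. By \eqref{decay} and Laplace's method, $\varepsilon\log\Omega_{m,N}$ converges to $G_m(a)$.
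\end{proof}

Now let $n\to\infty$ through even integers, and take
\[
a_1=\dots=a_n=\sqrt n,\qquad m=n-\lfloor2un^{2/3}\rfloor .
\]
Put $a_N=-\rho n^{1/6}$ if $\rho\in\R$, and $a_N=\sqrt n$ if $\rho=-\infty$. Then $2\sqrt nH$ has bulk rate $1$, and its diagonal rate is $\frac12-\frac12\rho n^{-1/3}$ or $1$, respectively. By \cite[Theorem 1.1]{DZ2}, this model converges locally uniformly in law to $\cL^\rho$. Applied with scaling parameter $n/2$, that theorem gives
\begin{equation}\label{hslimit}
n^{1/6}\Big(H(m,n)-\frac{m+n}{\sqrt n}\Big)\longrightarrow\cL^\rho(0,0;u,2)\quad\text{in law}.
\end{equation}

\begin{proposition}\label{prop:dl}
The variables $n^{1/6}\big(G_m(a)-(m+n)/\sqrt n\big)$ converge in law to the suprema in Theorem \ref{thm:dl}.
\end{proposition}

Theorem \ref{thm:dl} follows from this proposition, Corollary \ref{cor:zero} and \eqref{hslimit}.

To obtain \eqref{gse}, take $u=0$ and $\rho=-\infty$. By \cite[Corollary 1.9]{DZ1}, the process $\cL((0,0),0;(x,x),1)$ has the law of $\cA_1(x)+\cA_2(x)-2x^2$. By \cite{BBCS}, the law of $(2\sqrt nH(n,n)-4n)/(2^{4/3}n^{1/3})$ converges to $F_{\rm GSE}$. The left-hand side of \eqref{hslimit} is $2^{1/3}$ times this variable.

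\appendix

\section{Proofs of the convergence statements}\label{app}

Below, $c$ and $C$ are positive constants which do not depend on $N$ or $k$. We write $\Delta\tau_j=\tau_{j+1}-\tau_j$. For bounded $\tau_{k+1}-\tau_0$, the integral of $\prod_{j=0}^k\Delta\tau_j^{-1/2}$ over $\tau_1<\dots<\tau_k$ is at most $C^k/\Gamma(\frac{k+1}2)$ when $k\geq1$.

\begin{proof}[Proof of Proposition \ref{prop:half}]
Give the site $(i,j)$ the time $i+j-2$ and the height $j-i$. A path becomes a nearest-neighbour walk on the non-negative integers, going from $0$ to $n-m$ in $m+n-2$ steps.

Bulk weights have mean $1/2\lambda$. Diagonal weights have mean $\gamma/2\lambda$, where $\gamma=2\lambda/(\lambda+A)$ for $A\in\R$ and $\gamma=1$ for $A=\infty$. Write $w=(1+\eta)\EE w$. Then $\EE\eta^2=1/(2\lambda-1)$ in the bulk, and $\EE\eta^4=O(\lambda^{-2})$ at all sites. The factors $1+\eta$ at the two ends of the path tend to $1$, so we drop them.

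Let $K_L(x,y)$ be $2^{-L}$ times the sum of $\gamma^{\#\{\text{visits to }0\}}$ over non-negative walks of length $L$ from $x$ to $y$, counting both endpoints. Let $\pi_L$ be the law of simple random walk at time $L$, and put $r=\gamma-1$. Then
\begin{equation}\label{images}
K_L(x,y)=\pi_L(x-y)+r\pi_L(x+y)-(1-r^2)\sum_{l\ge1}r^{l-1}\pi_L(x+y+2l).
\end{equation}
Indeed, the right-hand side is correct at $L=0$ and solves the discrete heat equation in $y$. It also satisfies $K_L(x,-1)=rK_L(x,1)$, which is the required boundary condition.

Put $\hat K_\tau(x,y)=\frac\lambda2K_{\lambda^2\tau}(\lambda x,\lambda y)$. For $A\in\R$ we have $r=1-2A/\lambda+O(\lambda^{-2})$. So the local limit theorem gives
\[
\hat K_\tau(x,y)\to P^A_\tau(x,y),\qquad \hat K_\tau(x,y)\le Cp_{C\tau}(x-y)\quad(\lambda^{-2}\le\tau\le2t).
\]
For $A=\infty$ we have $r=0$. From $\pi_L(z+2)/\pi_L(z)=(L-z)/(L+z+2)$ we get $\hat K_\tau(x,y)\to P^\infty_\tau(x,y)$ for $x>0$, and $\lambda\hat K_\tau(0,y)\to P^\infty_\tau(0,y)$. The same ratio gives
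\[
K_L(x,y)\le CL^{-1/2}e^{-c(x-y)^2/L}\min\{1,(x+1)(y+1)/L\}.
\]
Thus, after shifting heights by one lattice unit, $\hat K_\tau(x,y)$ and $\lambda\hat K_\tau(0,y)$ are bounded on each lattice cell by $CP^\infty_{C\tau}(x,y)$ and $CP^\infty_{C\tau}(0,y)$, respectively. In both cases, the convergence of the kernels proves the statement about means.

Expanding $\prod(1+\eta)$ writes $\lambda^{m+n+\iota}Z^\hs(m,n)$ as a multilinear polynomial in the variables $2\eta/\lambda$. In the bulk their variance is asymptotic to $2\lambda^{-3}$, which is the area of a rescaled lattice cell. The coefficient of degree $k$ is
\[
\psi_k=\lambda^\iota\prod_{j=0}^k\hat K_{\Delta\tau_j}(x_j,x_{j+1}),
\]
up to a bounded factor for each diagonal site. We extend $\psi_k$ to be constant on cells. It converges almost everywhere to the kernel in \eqref{chaos}, taken at time $2t$. We claim that
\begin{equation}\label{L2}
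\int\psi_k^2\,dx_1\cdots dx_k\le C^{k+1}\prod_{j=0}^k\Delta\tau_j^{-1/2}.
\end{equation}

For $A\in\R$ this is a Gaussian integral. For $A=\infty$, the bounds above dominate $\psi_k$ by $C^{k+1}$ times the joint density, at the times $C\tau_j$, of a three-dimensional Bessel bridge started at $0$. Given its value at $C\tau_{j+1}$, the value of this bridge at $C\tau_j$ is the norm of a Gaussian vector in $\R^3$ with covariance $\varsigma_j^2I$, where $\varsigma_j^2=C\tau_j\Delta\tau_j/\tau_{j+1}$. Such a norm has density at most $C/\varsigma_j$. So the joint density is at most $C^k\prod_{j=0}^k\Delta\tau_j^{-1/2}$. As it has total mass one, \eqref{L2} follows.

By dominated convergence, first in space and then in time, each $\psi_k$ converges in $L^2$. Also $\|\psi_k\|_2^2\le C^{k+1}/\Gamma(\frac{k+1}2)$. By \cite[Theorem 2.3]{CSZ}, these two facts and the uniform integrability of the variables $\eta^2/\EE\eta^2$ imply joint convergence in law of the polynomials to the Wiener chaos series \eqref{chaos}.
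\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:full}]
For $s=\lambda t+x$ put
\[
f_N(x)=\lambda^mb_s(m,1),\qquad g_N(x)=\lambda^{n+\iota}b_s(N,1).
\]
The Brownian terms cancel in the ratio $g_N/f_N$, and
\[
f_N^2\,d(g_N/f_N)=\lambda^{m+n+\iota}\,y_{12}(s)\,ds,
\]
where $y_{12}$ is the minor from \eqref{minorSDE} with rows $m,N$. So $g_N/f_N$ is non-decreasing, and the measure on the left has total mass $\lambda^{m+n+\iota}\Omega_{m,N}$.

\smallskip
\emph{Step 1: convergence at fixed $x$.} We couple the $B_i$ to $\xi$, in the spirit of \cite{Nica}. Map $(s,\ell)$ to $(\tau,\zeta)=(s/\lambda,\ s-(N-\ell)/\lambda)$. Let $B_i(s)$ be $\lambda$ times the integral of $\xi$ over the image of $[0,s]\times(i-1,i]$. These are independent standard Brownian motions. If $A\in\R$, take $B_N=B$ instead.

Let $\mathcal Z_N(y,i;s)$ be $\lambda^i$ times the partition function from line $i$ at time $y$ to line $1$ at time $s$, where $i\le n+\iota$. Its chaos expansion in $\xi$ has kernels $\prod_{j=0}^kq_j$. Here $q_j$ is $\lambda$ times the probability that a Poisson variable of mean $\lambda^2\Delta\tau_j$ equals the number of lines descended. That number is $\lambda^2\Delta\tau_j-\lambda\Delta\zeta_j+O(1)$. The local limit theorem and exponential tilting give
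\[
q_j\to p_{\Delta\tau_j}(\Delta\zeta_j),\qquad q_j\le C\varsigma_j^{-1}e^{-|\Delta\zeta_j|/\varsigma_j},\quad\text{where }\varsigma_j^2=\Delta\tau_j+\lambda^{-2}.
\]
Bound the factor with the largest $\varsigma_j$ by its supremum, and integrate the squares of the others. This gives \eqref{L2} for these kernels too. The right-hand side of \eqref{L2} is uniformly integrable as $\tau_0$ and $\tau_{k+1}$ vary. So the chaos series converge in $L^2$, and we obtain
\[
f_N(x)\to Z_{-u}(t,x),\qquad \mathcal Z_N(y,n+\iota;s)\to Z_y(t,x)\qquad\text{in }L^2.
\]

For $A=\infty$ this includes $g_N(x)\to Y^\infty(t,x)$. For $A\in\R$ we have
\[
g_N(x)=\int_0^se^{B(y)-(A+\frac12)y}\mathcal Z_N(y,n;s)\,dy .
\]
The mean of $\mathcal Z_N(y,n;s)$ is a Gamma density evaluated at $s-y$, and it is at most $Ce^{-cy^2}$ for $y\ge0$. By dominated convergence, $g_N(x)\to Y^A(t,x)$ in $L^1$.

\smallskip
\emph{Step 2: bounded intervals.} Let $\lambda_m=\sqrt{m/t}$. By \cite[Theorem 3.9]{CH2}, the functions $x\mapsto\lambda_m^mb_{\lambda_mt+x}(m,1)$, formed with $a_1=\dots=a_m=\lambda_m+\frac12$, are tight in $C(\R)$ as $m\to\infty$. We have $\lambda-\lambda_m=O(1)$. So $f_N$ differs from these functions only by a bounded shift of the argument and a deterministic factor $e^{c_1+c_2x}$ with bounded $c_1,c_2$. Hence $f_N\to Z_{-u}(t,\cdot)$ locally uniformly in probability.

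By Step 1, the non-decreasing functions $g_N/f_N$ converge at each point, in probability, to the continuous function $Y^A/Z_{-u}$. That function is therefore non-decreasing, and for every $R$
\[
\int_{-R}^Rf_N^2\,d(g_N/f_N)\longrightarrow\int_{-R}^RZ_{-u}^2\,d(Y^A/Z_{-u})\quad\text{in probability}.
\]

\smallskip
\emph{Step 3: tails.} Since $W_j$ and $W_k$ are independent for $j\neq k$, the means $\EE y_{jk}$ solve the same linear differential equations as the minors of $\EE b_s$. So the mean of the measure $f_N^2\,d(g_N/f_N)$ is $\bar f_N^2\,d(\bar g_N/\bar f_N)$, where bars denote expectations. By Theorem \ref{thm:finite} and Proposition \ref{prop:half}, its total mass tends to $P^A_{2t}(0,u)$.

Its mass on $[-R,R]$ tends to that of $\bar f^2d(\bar g/\bar f)$. Here $\bar f=p_t(\cdot+u)$, and $\bar g=\int_0^\infty e^{-Ay}p_t(\cdot-y)\,dy$ or $\bar g=p_t$, according as $A\in\R$ or $A=\infty$. A Gaussian integral gives
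\[
\omega\big(p_t(\cdot+u),p_t(\cdot-y)\big)=-2p_{2t}'(u+y).
\]
It follows that $\omega(\bar f,\bar g)=P^A_{2t}(0,u)$; for $A\in\R$ one integrates by parts in $y$. Hence the expected mass outside $[-R,R]$ tends to zero as $N\to\infty$ and then $R\to\infty$. Together with Step 2, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dl}]
First let $\rho\in\R$. For a pair of paths counted in $G_m(a)$, let $y'=2n^{-1/3}y$ be the time at which the upper path leaves line $N$. Let $s=1+2n^{-1/3}x$ be the stopping time. Write $G(x,y)$ for the largest weight with given $x,y$.

\smallskip
\emph{Step 1: the maximizer $(x,y)$ is tight.} Put $\ell_n=(m+n)/\sqrt n=2\sqrt n+O(n^{1/6})$. By Corollary \ref{cor:zero} and \eqref{hslimit}, $G_m(a)=\ell_n+O_\PP(n^{-1/6})$. The same holds with $\rho+1$ in place of $\rho$. That replacement adds $n^{1/6}y'$ to the weight of the maximizing pair, so $y'=O_\PP(n^{-1/3})$.

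Next let $\varepsilon=n^{-1/3}$. Brownian scaling gives
\[
G_m((1\pm\varepsilon)a)\eqd G_m(a)/(1\pm\varepsilon)=(1\mp\varepsilon)\ell_n+O_\PP(n^{-1/6}).
\]
Evaluating the same maximizing pair with the new drifts gives
\[
G_m((1\pm\varepsilon)a)\ge G_m(a)\mp\varepsilon\big(\sqrt n(2s-y')+a_Ny'\big).
\]
The two signs together give $\sqrt n(2s-y')+a_Ny'=\ell_n+O_\PP(n^{1/6})$. Hence $s=1+O_\PP(n^{-1/3})$.

\smallskip
\emph{Step 2: convergence on compact sets.} Extend the $W_i$ to negative times. Write $W[\cdots]$ for last passage values of one path or of two disjoint paths, with endpoints given as (time, line). By \cite[Theorems 1.5 and 1.6]{DZ1}, the values
\begin{multline}\label{blpp}
n^{1/6}\Big(W\big[(\theta+2n^{-1/3}\mathbf y,\ n-\lfloor\theta n\rfloor)\to(\theta'+2n^{-1/3}\mathbf x,\ n-\lfloor\theta'n\rfloor)\big]\\
-2(\theta'-\theta)\sqrt n\Big)
\end{multline}
for two disjoint paths, on lines of drift $-\sqrt n$, converge in law to $\cL(\mathbf y,\theta;\mathbf x,\theta')$, locally uniformly in all arguments.

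Let $d=n-m$. Extending the lower path backwards to line $n$ gives
\[
G(x,y)\le W_N(y')+W\big[((-\tfrac dn,y'),n)\to((s,s),1)\big]-W\big[(-\tfrac dn,n)\to(0,m)\big].
\]
Routing the upper path down to line $m$ in time $d/n$ gives
\[
G(x,y)\ge W_N(y')+W\big[(y',n)\to(y'+\tfrac dn,m+1)\big]+W\big[((0,y'+\tfrac dn),m)\to((s,s),1)\big].
\]
If $d=0$, the one-path terms are absent. Otherwise, for fixed $y$, each of them is $d/\sqrt n+O_\PP(d^{1/3}n^{-1/2})$ by the Tracy--Widom limit for Brownian last passage percolation. This error is $o_\PP(n^{-1/6})$.

The two-path terms are instances of \eqref{blpp} with $\theta=0$ and $\theta=d/n\to0$, respectively, and they have the same limit. Also $n^{1/6}W_N(y')$ has the law of the process $\sqrt2B(y)+2\rho y$, and it is independent of the other terms. So, after subtracting $\ell_n$ and multiplying by $n^{1/6}$, the upper bound converges in law, locally uniformly, to
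\[
\sqrt2B(y)+2\rho y+\cL\big((-u,y),0;(x,x),1\big).
\]
The difference between the two bounds tends to zero in probability at each fixed $(x,y)$. The limit is continuous, so by using finite nets we see that the maxima over compact rectangles converge. Step 1 removes the restriction to compact rectangles.

\smallskip
For $\rho=-\infty$, line $N$ has the same drift as the others. The same argument then applies with $y'=0$, without the term $W_N(y')$, and with the starting line $n$ replaced by $N$ and $d=N-m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen, The Green's function of the parabolic Anderson model and the continuum directed polymer, arXiv:2208.11255.

\bibitem{AKQ} T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension $1+1$, Ann. Probab. 42 (2014).

\bibitem{BBCS} J. Baik, G. Barraquand, I. Corwin, T. Suidan, Pfaffian Schur processes and last passage percolation in a half-quadrant, Ann. Probab. 46 (2018).

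\bibitem{BR} J. Baik, E. Rains, Algebraic aspects of increasing subsequences, and The asymptotics of monotone subsequences of involutions, Duke Math. J. 109 (2001).

\bibitem{BW} G. Barraquand, S. Wang, An identity in distribution between full-space and half-space log-gamma polymers, arXiv:2108.08737.

\bibitem{BO} F. Baudoin, N. O'Connell, Exponential functionals of Brownian motion and class-one Whittaker functions, arXiv:0809.2506.

\bibitem{BOZ} E. Bisi, N. O'Connell, N. Zygouras, The geometric Burge correspondence and the partition function of polymer replicas, arXiv:2001.09145.

\bibitem{BCR} A. Borodin, I. Corwin, D. Remenik, Multiplicative functionals on ensembles of non-intersecting paths, Ann. Inst. H. Poincar\'e Probab. Statist. 51 (2015).

\bibitem{CSZ} F. Caravenna, R. Sun, N. Zygouras, Polynomial chaos and scaling limits of disordered systems, J. Eur. Math. Soc. 19 (2017).

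\bibitem{Chh} R. Chhaibi, Littelmann path model for geometric crystals, Whittaker functions on Lie groups and Brownian motion, arXiv:1302.0902.

\bibitem{CH1} I. Corwin, A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014).

\bibitem{CH2} I. Corwin, A. Hammond, KPZ line ensemble, Probab. Theory Related Fields 166 (2016).

\bibitem{CQR} I. Corwin, J. Quastel, D. Remenik, Continuum statistics of the Airy$_2$ process, Comm. Math. Phys. 317 (2013).

\bibitem{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, The directed landscape, Acta Math. 229 (2022).

\bibitem{DZ1} D. Dauvergne, L. Zhang, Disjoint optimizers and the directed landscape, arXiv:2102.00954.

\bibitem{DZ2} D. Dauvergne, L. Zhang, The directed landscape in half-space, arXiv:2604.10020.

\bibitem{EK} S. Ethier, T. Kurtz, Markov Processes: Characterization and Convergence, Wiley, 1986.

\bibitem{FW} W. FitzGerald, J. Warren, Point-to-line last passage percolation and the invariant measure of a system of reflecting Brownian motions, arXiv:1904.03253.

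\bibitem{JK} I.-S. Jang, J.-H. Kwon, Quantum nilpotent subalgebras of classical quantum groups and affine crystals, arXiv:1810.02103.

\bibitem{Joh} K. Johansson, Discrete polynuclear growth and determinantal processes, Comm. Math. Phys. 242 (2003).

\bibitem{Knu} D. Knuth, Overlapping Pfaffians, Electron. J. Combin. 3 (1996).

\bibitem{Kos} B. Kostant, The solution to a generalized Toda lattice and representation theory, Adv. Math. 34 (1979).

\bibitem{NR} G. B. Nguyen, D. Remenik, Non-intersecting Brownian bridges and the Laguerre Orthogonal Ensemble, Ann. Inst. H. Poincar\'e Probab. Statist. 53 (2017).

\bibitem{Nica} M. Nica, Intermediate disorder limits for multi-layer semi-discrete directed polymers, arXiv:1609.00298.

\bibitem{OSZ} N. O'Connell, T. Sepp\"al\"ainen, N. Zygouras, Geometric RSK correspondence, Whittaker functions and symmetrized random polymers, Invent. Math. 197 (2014).

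\bibitem{OY} N. O'Connell, M. Yor, Brownian analogues of Burke's theorem, Stochastic Process. Appl. 96 (2001).

\bibitem{Par} S. Parekh, Positive random walks and an identity for half-space SPDEs, Electron. J. Probab. 27 (2022).

\bibitem{PS} M. Pr\"ahofer, H. Spohn, Scale invariance of the PNG droplet and the Airy process, J. Stat. Phys. 108 (2002).

\bibitem{SI} T. Sasamoto, T. Imamura, Fluctuations of the one-dimensional polynuclear growth model in half-space, J. Stat. Phys. 115 (2004).

\bibitem{Syed} F. Syed, From the persymmetric to the half-space Airy sheet, arXiv:2612.06261.

\bibitem{Wu} X. Wu, Intermediate disorder regime for half-space directed polymers, J. Stat. Phys. 181 (2020).

\end{thebibliography}

\end{document}
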